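\documentclass[11pt,a4paper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\av}[1]{\langle #1\rangle}

\title{The Heisenberg chain on rhombic tilings:\\
superdiffusion of spin and vanishing of the Drude weight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the isotropic Heisenberg chain, and its $\SU(d)$ version, at infinite
temperature. Its spin diffusivity $D(t)$ is conjectured to grow like $t^{1/3}$.
We prove a time-averaged lower bound with this exponent:
$\int_0^T D(t)\,dt/t\ge cT^{1/3}$. We also prove that $D(t)\le Ct^{6/7}$, so the
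spin Drude weight is zero. Spin transport is therefore neither diffusive nor
ballistic. The same holds for the integrable brickwork circuits.

Space-time is viewed as a rhombic tiling, to which we add tracks carrying a large
spin. By the Yang--Baxter equation, the 2-point function of the height does not
depend on the order in which tracks cross. Both bounds follow by moving the added
tracks to positions where their effect can be computed.
\end{abstract}

\section{The Heisenberg chain at infinite temperature}

Little has been proved about transport in the one-dimensional Heisenberg model,
even at infinite temperature, where the equilibrium state is trivial. Spin is
conjectured to spread over a distance $t^{2/3}$ in time $t$. This exponent was
found numerically \cite{Z,LZP}, explained through generalised hydrodynamics
\cite{GV} and observed in experiments \cite{Sch,Wei,Ros}. It is predicted for a
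large class of integrable chains with non-abelian symmetry \cite{IDGVW}; see
\cite{BGI} for a survey.

The closest results known to us are the following. Prosen \cite{P} bounded the
diffusion constant from below by a positive number. Ilievski, De Nardis, Medenjak
and Prosen \cite{IDMP} concluded that it is infinite, by evaluating a bound of
\cite{MKP} with the thermodynamic Bethe ansatz. Doyon \cite{D} obtained bounds on
superdiffusion exponents under clustering assumptions. In the other direction,
the arguments of \cite{Zo,CPC} for the absence of ballistic transport rest on the
string description of the Bethe spectrum. We know of no unconditional power-law
improvement on either the diffusive or the ballistic bound. We prove both here,
without the Bethe ansatz.

Our method comes from the work of Glazman and Manolescu \cite{GM} on self-avoiding
walk, itself in the line of Baxter's $Z$-invariance \cite{B}. They use the
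Yang--Baxter equation to show that a 2-point function is unchanged when the
columns of a rhombic tiling are permuted. They then move a column to the end of
the tiling, where its effect is explicit. We apply these two steps to tilings of
space-time.

We turn to the definitions. Fix $d\ge2$ and place a copy of $V=\C^d$ at each site
of $\Z$. Let $P$ exchange the two factors of $V\otimes V$, and set
\[
 H=\sum_{x\in\Z}P_{x,x+1},\qquad A(t)=e^{itH}Ae^{-itH}.
\]
For $d=2$ this is the spin-$\frac12$ Heisenberg chain, up to normalisation. The
infinite-temperature state $\av{\cdot}$ is the normalised trace. We write
$\|A\|^2=\av{A^*A}$, and all partial traces are normalised. Fix a traceless
Hermitian matrix $q$ on $V$ with $\av{q^2}=1$, called the \emph{charge}; for $d=2$
it is a Pauli matrix. Define
\[
 S(x,t)=\av{q_0\,q_x(t)},\qquad \hat S(k,t)=\sum_x e^{-ikx}S(x,t),\qquad
 D(t)=\frac1{2t}\sum_x x^2S(x,t).
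\]
The \emph{diffusivity} $D(t)$ is non-negative, by the Green--Kubo formula
\eqref{eq:GK} below. It is bounded for a diffusive system, and the conjecture is
that $D(t)\asymp t^{1/3}$.

\begin{theorem}\label{thm:lower}
There exists $c=c(d)>0$ such that, for all $T\ge1$,
\[
 \int_0^T D(t)\,\frac{dt}{t}\ \ge\ c\,T^{1/3}.
\]
In particular, $\limsup_{t\to\infty}t^{-1/3}D(t)>0$.
\end{theorem}

The corresponding dynamical exponent $3/2$ appears in each Fourier mode.

\begin{proposition}\label{prop:modes}
There exists $c=c(d)>0$ such that, for all $0<|k|\le1$,
\[
 \int_0^{|k|^{-3/2}}\big(1-\hat S(k,t)\big)\frac{dt}{t^2}\ \ge\ c\,|k|^{3/2}.
\]
\end{proposition}

For a diffusive mode, the left-hand side would be of order $k^2\log(1/|k|)$.
Our second theorem excludes ballistic transport. The limit of $D(t)/t$ is, up to
normalisation, the spin \emph{Drude weight}.

\begin{theorem}\label{thm:upper}
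There exists $C=C(d)$ such that $D(t)\le Ct^{6/7}$ for all $t\ge1$. In particular,
the spin Drude weight is zero.
\end{theorem}

These results do not give the full conjecture. The lower bound has the predicted
exponent but is averaged in time, and the exponent $6/7$ is not expected to be
sharp. We do not treat finite temperatures or the limiting shape of $S$.

Both theorems are first proved in discrete time. For $\tau>0$, consider the
unitary gate
\[
 \check R=\frac{1-i\tau P}{1-i\tau},
\]
which equals $e^{-iP\arctan\tau}$ up to a phase. One period of the
\emph{brickwork circuit} \cite{VZP} applies $\check R$ to all bonds $(2a,2a+1)$,
then to all bonds $(2a+1,2a+2)$. Write $A[t]$ for the evolution of $A$ by
$t\in\Z$ periods, and set
\[
 Q_a=q_{2a+1}+q_{2a+2},\qquad D_\tau(t)=\frac1t\sum_a a^2\av{Q_0\,Q_a[t]}.
\]

\begin{theorem}\label{thm:circuit}
For any $d\ge2$ and $\tau>0$ there exist $c,C>0$ such that, for all large integers $T$,
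\[
 \sum_{t=1}^T\frac{D_\tau(t)}{t}\ge c\,T^{1/3}
 \qquad\text{and}\qquad D_\tau(T)\le C\,T^{6/7}.
\]
\end{theorem}

Here is where the exponent comes from. A track of spin about $m$ loses its
orientation at a rate of order $m^{-2}$ per site crossed. The derivative of this
rate in the crossing angle is of order $m^{-3}$. Time evolution is generated by a
difference of angles, so a length $m^2$ is matched with a time $m^3$.

Several ingredients are borrowed. The large-spin gates are those of Kulish,
Reshetikhin and Sklyanin \cite{KRS}; they were used in \cite{IMP} to construct
quasilocal conserved quantities. Large bound states are central to the heuristics
of \cite{GV}. Computing correlations along a track by iterating a channel is
familiar from \cite{BKP}, and bounding transport by an overlap with the current
goes back to Mazur \cite{M}.

Below, constants $c,C>0$ depend only on $d$ and, for circuits, on an upper bound
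for $\tau$.

\section{Spin current}\label{sec:current}

This section expresses the diffusivities through spectral measures of the current.
We use the Lieb--Robinson bound \cite{LR,NSY} in the following form. Consider a
nearest-neighbour Hamiltonian, piecewise constant in time, whose terms have
operator norm at most $1$. Let $A$ act on two neighbouring sites. Deleting all
terms at distance more than $r$ from these sites changes the evolution of $A$ at
time $t$ by at most $C\|A\|_{\rm op}e^{v|t|-r}$ in operator norm, with $v$ a
universal constant. This bound justifies the sums over $\Z$ in this paper.

\subsection{Continuous time}

The current $j_x=i[q_x,P_{x,x+1}]$ satisfies $\dot q_x=j_{x-1}-j_x$. Set
$g(x,t)=\av{j_0\,j_x(t)}$, so that $g(x,0)=2\cdot\mathbf 1_{x=0}$. The sum
$\sum_xe^{-ikx}g(x,t)$ is the limit of $L^{-1}\av{A_L^*A_L(t)}$, where
$A_L=\sum_{x=1}^Le^{-ikx}j_x$. It is thus positive definite in $t$, and
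\[
 \sum_xe^{-ikx}g(x,t)=\int e^{i\omega t}\,\sigma_k(d\omega)
\]
for positive measures $\sigma_k$ of mass $2$, weakly continuous in $k$. The same
reasoning gives $|\hat S|\le1$.

By reflection symmetry and cyclicity of the trace, $S$ and $g$ are real and even
in each variable. The continuity equation gives
$\partial_t^2S(x,t)=g(x+1,t)-2g(x,t)+g(x-1,t)$. Integrating twice,
\begin{equation}\label{eq:GK}
 1-\hat S(k,t)=4\sin^2\tfrac k2\int\frac{1-\cos\omega t}{\omega^2}\,\sigma_k(d\omega),
 \qquad
 D(t)=\int\frac{1-\cos\omega t}{t\,\omega^2}\,\sigma_0(d\omega).
\end{equation}
Average the first identity over $t$ and apply Fatou's lemma to get
$\int\omega^{-2}d\sigma_k\le(2\sin^2\frac k2)^{-1}$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:pi}
 \int\frac{\sigma_{k+\pi}(d\omega)}{|\omega|}\le2\qquad\text{for }|k|\le1.
\end{equation}

\subsection{Discrete time}

The charge moved by the gate on $(2a,2a+1)$ is
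\[
 j^\tau_a=q_{2a}-\check R^*q_{2a}\check R
 =\frac{\tau j_{2a}+\tau^2(q_{2a}-q_{2a+1})}{1+\tau^2},
 \qquad \|j_a^\tau\|^2\le2\tau^2.
\]
Running $t$ periods amounts to running a Hamiltonian as above for a time at most
$2\tau|t|$. Traceless operators with disjoint supports are orthogonal, so
\begin{equation}\label{eq:LR}
 |\av{j^\tau_0\,j^\tau_a[t]}|\le C\tau^2e^{2v\tau|t|-|a|}.
\end{equation}
As before, there are positive measures $\mu_K$ on the unit circle $\T$, weakly
continuous in $K$, with
\[
 \sum_ae^{-iKa}\av{j^\tau_0\,j^\tau_a[t]}=\int\eta^t\,\mu_K(d\eta).
\]
We have $Q_a[t]-Q_a=\sum_{s=0}^{t-1}(j^\tau_a[s]-j^\tau_{a+1}[s])$. Take the inner
product of this identity with the one for $a=0$, multiply by $a^2$ and sum over
$a$. The result is
\begin{equation}\label{eq:GKcircuit}
 D_\tau(t)=t\int|\varphi_t(\eta)|^2\mu_0(d\eta),
 \qquad\text{where}\quad\varphi_t(\eta)=\frac1t\sum_{s=0}^{t-1}\eta^s.
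\end{equation}

\begin{lemma}\label{lem:trotter}
Write $\eta=e^{i\tau\omega}$ with $\omega\in(-\pi/\tau,\pi/\tau]$. As $\tau\to0$,
the measure $\tau^{-2}\mu_{2k}$, in the variable $\omega$, converges weakly to
$\frac12(\sigma_k+\sigma_{k+\pi})$.
\end{lemma}

\begin{proof}
On a finite interval, $\lfloor t/\tau\rfloor$ periods of the circuit converge to
the evolution by $H$ for time $t$, by the Lie product formula. The Lieb--Robinson
bound is uniform in $\tau$, hence
$\tau^{-2}\av{j_0^\tau j_a^\tau[\lfloor t/\tau\rfloor]}\to g(2a,t)$. By
\eqref{eq:LR} we may sum over $a$:
\[
 \tau^{-2}\int\eta^{\lfloor t/\tau\rfloor}d\mu_{2k}\longrightarrow
 \sum_ae^{-2ika}g(2a,t)=\tfrac12\int e^{i\omega t}\,d(\sigma_k+\sigma_{k+\pi}).
\]
For $t=0$, this is convergence of the total masses. Given a smooth compactly
supported function of $\omega$, expand it in a Fourier series on
$(-\pi/\tau,\pi/\tau]$. Its integrals then converge by dominated convergence.
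\end{proof}

\section{The Yang--Baxter equation}\label{sec:YB}

\subsection{Gates with a large spin}

Fix $n\ge1$ and let $W\subset V^{\otimes n}$ be the space of symmetric tensors.
For a matrix $X$ on $V$, let $X_W$ be the restriction of $X_1+\dots+X_n$ to $W$.
On $V\otimes W$, with the factor $V$ labelled $0$, define for real $u$
\[
 m=\frac{n+1}2,\qquad M=\sum_{l=1}^nP_{0l}-\frac{n-1}2,\qquad
 R(u)=\frac{u+iM}{u+im}.
\]
Set also
\begin{equation}\label{eq:N}
 p(u)=\frac1{u^2+m^2},\qquad N=\frac{n(n+d)}{d+1}\in\Big[\frac{2m^2}{d+1},\,4m^2\Big].
\end{equation}

\begin{lemma}\label{lem:gate}
The operator $R=R(u)$ is unitary, has inverse $R(-u)$, and commutes with $X+X_W$
for every $X$. Moreover $\|\partial_uR\|_{\rm op}\le2/m$. If $X$ is traceless, then so
is $X_W$, and
\begin{equation}\label{eq:channel}
 \|X_W\|^2=N\|X\|^2,\qquad \tr_V(R^*X_WR)=(1-p(u))X_W,\qquad \tr_V(R^*XR)=p(u)X_W.
\end{equation}
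\end{lemma}

\begin{proof}
For $l\ne l'$ we have $P_{0l}P_{0l'}=P_{0l'}P_{ll'}$, and $P_{ll'}=1$ on $W$.
Hence $A=\sum_lP_{0l}$ satisfies $A^2=n+(n-1)A$, that is $M^2=m^2$. The eigenvalues
of $R(u)$ are therefore $1$ and $(u-im)/(u+im)$. Since permutations commute with
$X+X_W$, the first claims follow.

The normalised trace on $W$ has the two-factor density matrix $(1+P)/(d(d+1))$.
This gives $\av{X_W}=0$ and $\|X_W\|^2=\big(n+\frac{n(n-1)}{d+1}\big)\|X\|^2$.

In terms of matrix units, $A=\sum_{a,b}E_{ab}\otimes(E_{ba})_W$. Thus $\tr_VM$ is
a scalar, and
\[
 \tr_V[M,[M,X_W]]=\frac1d\Big(\sum_{a,b}[E_{ba},[E_{ab},X]]\Big)_W=2X_W.
\]
Together with $M^2=m^2$, this yields $\tr_V(MX_WM)=(m^2-1)X_W$. Expanding
$R^*X_WR$ gives the second identity of \eqref{eq:channel}. The third follows since
$R$ commutes with $X+X_W$.
\end{proof}

\begin{proposition}[Yang--Baxter equation \cite{KRS}]\label{prop:YB}
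On $V\otimes V\otimes W$, with factors labelled $1,2,3$,
\[
 (u-u'+iP_{12})\,R_{13}(u)\,R_{23}(u')=R_{23}(u')\,R_{13}(u)\,(u-u'+iP_{12}).
\]
\end{proposition}

\begin{proof}
Clear the denominators and move $P_{12}$ to the right. The difference of the two
sides becomes $(u-u')\big((M_{23}-M_{13})P_{12}-[M_{13},M_{23}]\big)$. It vanishes
because $[P_{1l},P_{2l}]=(P_{2l}-P_{1l})P_{12}$ for each factor $l$ of $W$.
\end{proof}

\subsection{Tilings and heights}

We use tracks of three types. Their spaces are $V_1=V_2=V$ and $V_3=W$, their
charges are $q$, $q$ and $q_W$, and their \emph{angles} (spectral parameters) are
\[
 \theta_1=\tau,\qquad\theta_2=0,\qquad\theta_3=-m.
\]
For $\alpha=1,2$ put $u_\alpha=\theta_\alpha-\theta_3$. Define gates
$\check R_{\alpha\beta}:V_\alpha\otimes V_\beta\to V_\beta\otimes V_\alpha$ as
follows. The gate $\check R_{\alpha3}$ is $R(u_\alpha)$ followed by the exchange
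of the factors, $\check R_{12}=P(\tau+iP)/(\tau+i)=\check R$, and
$\check R_{\beta\alpha}=\check R_{\alpha\beta}^{-1}$. Each gate conserves the total
charge of its two factors.

Fix a large box in $\Z^3$. A \emph{path} goes from its lowest corner to its highest
one by steps $e_1,e_2,e_3$. We regard it as a word $w$ in the letters $1,2,3$, and
attach to it the space $\mathcal H_w=\bigotimes_iV_{w_i}$. A \emph{move} exchanges
two consecutive distinct letters and applies the corresponding gate. It pushes the
path across a unit square, which is a rhombus in a planar projection. A sequence of
moves in which no two letters cross twice sweeps out a rhombic tiling, and each
letter traces a track of this tiling.

\begin{corollary}\label{cor:tiling}
The unitary $\mathcal H_w\to\mathcal H_{w'}$ given by a sequence of moves from $w$
to $w'$ depends only on $w$ and $w'$.
\end{corollary}

\begin{proof}
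On $\bigoplus_w\mathcal H_w$, let $s_i$ perform the move at positions $i,i+1$, or act
as the identity when the letters there are equal. Then $s_i^2=1$, and
$s_is_j=s_js_i$ for $|i-j|\ge2$. The relation $s_is_{i+1}s_i=s_{i+1}s_is_{i+1}$ is
immediate when two of the three letters agree. Otherwise, it says that the product
of the gates around the cycle of six orderings of $1,2,3$ is the identity. This is
Proposition~\ref{prop:YB}. Thus the $s_i$ define a representation of the symmetric
group. All sequences of moves from $w$ to $w'$ realise the same permutation, namely
the one that keeps equal letters in order.
\end{proof}

We use these unitaries to identify operators on all the spaces $\mathcal H_w$. The
identification preserves the trace. For a point $x$ of the box, choose a path
through $x$, and define the \emph{height} $h(x)$ as the total charge of the steps
preceding $x$. Two paths through $x$ are related by moves that keep $x$ on the
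path. By conservation of charge, $h(x)$ does not depend on the choice.

\begin{proposition}\label{prop:2pt}
The 2-point function $G(y-x)=\|h(y)-h(x)\|^2$ depends only on $y-x$, and not on the
box. There is a positive measure $\rho$ on $\T^3\setminus\{(1,1,1)\}$ such that
\begin{equation}\label{eq:spectral}
 \big\langle(h(x)-h(x'))(h(y)-h(y'))\big\rangle
 =\int\overline{(z^x-z^{x'})}\,(z^y-z^{y'})\,\rho(dz)
\end{equation}
for all $x,x',y,y'\in\Z^3$, where $z^x=z_1^{x_1}z_2^{x_2}z_3^{x_3}$.
\end{proposition}

\begin{proof}
Let $x\wedge y$ and $x\vee y$ be the coordinatewise minimum and maximum. Take two
paths through both of these points, one visiting $x$ and the other $y$, which agree
before $x\wedge y$ and after $x\vee y$. By Corollary~\ref{cor:tiling}, we may relate
them by moves between these two points. Then $h(y)-h(x)$ acts only on the
corresponding steps, by an operator determined by $y-x$.

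Being a squared Hilbert distance on every finite set, $G$ is even and conditionally
negative definite, with $G(0)=0$. The L\'evy--Khintchine formula \cite[\S18]{BF}
states that such a function is the sum of a non-negative quadratic form and of
$\int|1-z^x|^2\rho(dz)$, with $\rho$ invariant under $z\mapsto\bar z$. The charges
along a path are orthogonal, so $G$ grows linearly on each axis. Hence the
quadratic form is zero. Polarisation gives \eqref{eq:spectral}.
\end{proof}

The circuit lives in the plane $x_3=0$. Take a path which follows the staircase
$\dots1212\dots$ through the origin over a long stretch. Label by $2a$ its step
from $(a,a,0)$ to $(a+1,a,0)$. Replacing each pair $12$ by $21$ applies the first
layer of the circuit. Doing so again applies the second layer, and leaves the
staircase translated by $e_2-e_1$. The ends of the stretch play no role, since the
circuit has a finite speed of propagation. Therefore
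\[
 j^\tau_a[t]=J(a-t,a+t,0),\qquad\text{where}\quad J(y)=h(y+e_1)-h(y+e_2).
\]
Put $\zeta=z_1z_2=e^{iK}$ and $\eta=z_2/z_1$, so that $|z_1-z_2|=|1-\eta|$.
Comparing Fourier coefficients through \eqref{eq:spectral}, we find that
\begin{equation}\label{eq:image}
 \text{the image of }|1-\eta|^2\rho\text{ under }(K,\eta)\text{ is }
 \tfrac{dK}{2\pi}\,\mu_K(d\eta).
\end{equation}
The measures $\mu_K$ do not depend on $m$, which we are free to choose.

\section{The 2-point function and superdiffusion}

\subsection{Correlations along a track of large spin}

Set $r_\alpha=1-p(u_\alpha)\in(0,1)$ for $\alpha=1,2$, and $r=r_1r_2$. Let
$\xi(x)=h(x+e_3)-h(x)$.

\begin{lemma}\label{lem:explicit}
For $x=(a,b,0)$ with $a,b\ge0$,
\[
 \av{\xi(0)\xi(x)}=Nr_1^ar_2^b,\quad
 \av{\xi(0)(h(x)-h(0))}=N(1-r_1^ar_2^b),\quad
 \av{\xi(0)(h(-x)-h(0))}=0.
\]
\end{lemma}

\begin{proof}
Take a path through $0$, $e_3$ and $x+e_3$, and move the letter $3$ to the right
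across the next $a+b$ letters. Its charge is $\xi(0)$ before the moves and $\xi(x)$
after them. Trace out the crossed factors, starting with the last one. By
\eqref{eq:channel}, a factor of type $\alpha$ multiplies $q_W$ by $r_\alpha$. This
proves the first identity.

Increments over disjoint parts of one path are orthogonal. This gives the third
identity, and also the second, because
$h(x)-h(0)=\xi(0)+\big(h(x+e_3)-h(e_3)\big)-\xi(x)$.
\end{proof}

Consider the finite measures $|z_3-1|^2\rho$ and $\overline{(z_3-1)}(z_1-z_2)\rho$.
By \eqref{eq:spectral} and Lemma~\ref{lem:explicit}, the integrals of $\zeta^a$
against them are, for $a\in\Z$,
\[
 \av{\xi(0)\xi(a,a,0)}=Nr^{|a|}\qquad\text{and}\qquad
 \av{\xi(0)J(a,a,0)}=N(r_2-r_1)\,r^a\,\mathbf 1_{a\ge0}.
\]
Their images under $K$ thus have the following densities with respect to $dK/2\pi$:
\begin{equation}\label{eq:densities}
 \frac{N(1-r^2)}{|1-re^{iK}|^2}\le\frac{2N}{|1-re^{iK}|}
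 \qquad\text{and}\qquad\frac{N(r_2-r_1)}{1-re^{-iK}}.
\end{equation}
The second density is an overlap between the current and the large spin. Since
$|z_3-1|\le2$ for every $m$, a large overlap forces the current to have weight at
low frequencies.

\begin{proposition}\label{prop:main}
For all $m\in\{1,\frac32,2,\dots\}$ with $m\ge\tau$, and all $K\in[-\pi,\pi]$,
\[
 \int\frac{\mu_K(d\eta)}{|1-\eta|+\tau/(20m^3)}\ \ge\
 \frac{\tau\,m}{15(d+1)(1+m^2|K|)}.
\]
\end{proposition}

\begin{proof}
For $s\ge0$, $0\le y\le2$ and $\delta>0$,
\[
 sy-\delta y^2\le\min\Big(\frac{s^2}{4\delta},\,2s\Big)\le\frac{3s^2}{s+\delta};
\]
for the last step, distinguish $s\le8\delta$ from $s\ge8\delta$. Apply this with
$s=|1-\eta|$ and $y=|z_3-1|$. Multiply by a continuous function $f(K)\ge0$ and
integrate against $\rho$. Now let $f$ concentrate at a given $K$. Using
\eqref{eq:image}, \eqref{eq:densities} and the continuity of all densities, we obtain
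\begin{equation}\label{eq:overlap}
 \frac{N(|r_1-r_2|-2\delta)}{|1-re^{iK}|}\le3\int\frac{\mu_K(d\eta)}{|1-\eta|+\delta}.
\end{equation}
Since $u_1=m+\tau$, $u_2=m$ and $\tau\le m$,
\[
 r_1-r_2=\frac{\tau(2m+\tau)}{2m^2\,(m^2+(m+\tau)^2)}\ge\frac{\tau}{5m^3},
 \qquad |1-re^{iK}|\le\frac1{m^2}+|K|.
\]
Insert these bounds and $N\ge2m^2/(d+1)$ in \eqref{eq:overlap}, with
$\delta=\tau/(20m^3)$.
\end{proof}

\subsection{Proof of the lower bound in Theorem~\ref{thm:circuit}}

If $t|1-\eta|\le1$, then $\operatorname{Re}\eta^s\ge\frac12$ for $0\le s<t$, so
$|\varphi_t(\eta)|\ge\frac12$. Also $\varphi_1=1$. Hence
$\sum_{t=1}^T|\varphi_t(\eta)|^2\ge\frac18\min(T,|1-\eta|^{-1})$, and
\eqref{eq:GKcircuit} gives
\[
 \sum_{t=1}^T\frac{D_\tau(t)}t\ge\frac18\int\frac{\mu_0(d\eta)}{|1-\eta|+1/T}.
\]
For $T$ large, apply Proposition~\ref{prop:main} with $K=0$ and the largest $m$ such
that $20m^3\le\tau T$. The right-hand side is then at least $c\,\tau^{4/3}T^{1/3}$. \qed

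\subsection{Proofs of Theorem~\ref{thm:lower} and Proposition~\ref{prop:modes}}

\begin{lemma}\label{lem:sigma}
For $0<\varepsilon\le1$ and $|k|\le1$,
\[
 \int\frac{\sigma_k(d\omega)}{|\omega|+\varepsilon}\ \ge\ c\,\big(\varepsilon+|k|^{3/2}\big)^{-1/3}.
\]
\end{lemma}

\begin{proof}
In Proposition~\ref{prop:main}, take $K=2k$, divide by $\tau$, and let $\tau\to0$
with $m$ fixed. In the variable $\omega$, the integrands are uniformly bounded and
converge locally uniformly. Lemma~\ref{lem:trotter} and \eqref{eq:pi} give
\[
 \int\frac{\sigma_k(d\omega)}{|\omega|+1/(20m^3)}\ge\frac{2m}{15(d+1)(1+2m^2|k|)}-2.
\]
Let $\lambda=\varepsilon+|k|^{3/2}$. If $\lambda$ is small, take the largest $m$
with $20m^3\le1/\lambda$. Then $\varepsilon\le1/(20m^3)$ and $m^2|k|\le1$, which
proves the claim. For $\lambda$ bounded away from $0$, it suffices to note that
$\int(|\omega|+1)^{-1}d\sigma_k$ is positive and continuous in $k$.
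\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower} and Proposition~\ref{prop:modes}]
Since $1-\cos y\ge y^2/3$ for $|y|\le1$,
\[
 \int_0^T\frac{1-\cos\omega t}{\omega^2t^2}\,dt\ge\frac1{3(|\omega|+1/T)}.
\]
Integrate against $\sigma_k$, and use \eqref{eq:GK} and Lemma~\ref{lem:sigma} with
$\varepsilon=1/T$. The choice $k=0$ gives the inequality of Theorem~\ref{thm:lower},
and the choice $T=|k|^{-3/2}$ gives Proposition~\ref{prop:modes}. Finally,
$0\le D(t)\le t$ by \eqref{eq:GK}. If $D(t)=o(t^{1/3})$, the integral in
Theorem~\ref{thm:lower} would thus be $o(T^{1/3})$, a contradiction.
\end{proof}

\section{Vanishing of the Drude weight}

The upper bound has two steps. We first show that the current decorrelates when it
crosses many tracks of type $3$, so that little of its spectral weight lies near
$z_3=1$. The remaining weight is then controlled by the first density in
\eqref{eq:densities}.

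\subsection{Currents separated by tracks of large spin}

Set
\[
 \gamma(a,b)=\av{J(0)J(a,a,b)}=\int\zeta^az_3^b\,|1-\eta|^2d\rho .
\]
Note that $\gamma(-a,-b)=\gamma(a,b)$.

\begin{lemma}\label{lem:local}
There exist constants $\kappa<1$ and $m_0$ such that
$|\gamma(0,b)|\le2\tau^2\kappa^{|b|}$ for all $m\ge m_0$ and $b\in\Z$.
\end{lemma}

\begin{proof}
Let $b\ge0$. In the word $12\,3\cdots3$ starting at the origin, move the $b$ letters
$3$ to the left, one by one. Tracing them out gives
$\gamma(0,b)=\av{j_0^\tau\,\Psi^b(j_0^\tau)}$, where, for $Y$ acting on $V\otimes V$,
\[
 \Psi(Y)=\tr_W(U^*YU),\qquad U=R_{13}(u_1)R_{23}(u_2).
\]
The map $\Psi$ commutes with conjugation by $\SU(d)$. It therefore preserves the
orthogonal complement $\mathcal E$ of the invariant operators. As $q$ is traceless
and $\check R$ is invariant, $j_0^\tau\in\mathcal E$. It remains to bound the norm of
$\Psi$ on $\mathcal E$.

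By Schur's lemma, $\tr_W$ is the average of the states $\psi^{\otimes n}$ over a
uniform unit vector $\psi\in V$. Let $\Pi$ be the projection on $\psi$. For each
matrix $X$,
\[
 n^{-1}X_W\,\psi^{\otimes n}=(\psi^*X\psi)\,\psi^{\otimes n}+O(n^{-1/2}).
\]
Thus $M/m$ acts on $V\otimes\psi^{\otimes n}$ as $2\Pi-1$, up to a vanishing error.
Since $u_\alpha/m\to1$, the gate $R(u_\alpha)$ acts there as the unitary
$k_\psi=\Pi-i(1-\Pi)$, again up to a vanishing error. Hence, uniformly for bounded $\tau$,
\[
 \Psi(Y)\xrightarrow[m\to\infty]{}\Psi_\infty(Y)
 =\int(k_\psi^{\otimes2})^*\,Y\,k_\psi^{\otimes2}\,d\psi.
\]
Suppose that $\|\Psi_\infty(Y)\|=\|Y\|$. By strict convexity the integrand is
constant, so $Y$ commutes with all $(k_\psi k_{\psi'}^{-1})^{\otimes2}$. The elements
$k_\psi k_{\psi'}^{-1}$ generate a non-trivial connected normal subgroup of
$\SU(d)$, whose closure must be $\SU(d)$. Thus $Y$ is invariant. Since $\mathcal E$
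is finite-dimensional, $\Psi_\infty$ has norm less than $1$ on it. The claim follows.
\end{proof}

\begin{lemma}\label{lem:far}
For $a\ne0$ and $b\in\Z$, we have $|\gamma(a,b)|\le100\,\tau^2|b|^3/m^4$.
\end{lemma}

\begin{proof}
We may assume that $b\ge0$. If $a\ge1$ or $b=0$, the two currents act on disjoint
parts of one path, and $\gamma(a,b)=0$. Suppose from now on that $a\le-1$ and $b\ge1$.

First consider one factor $V$ crossing copies $W_1,\dots,W_b$ of $W$, with gates
$R_i=R(u)$ on $V\otimes W_i$. Put $Y_b=q$ and $Y_{i-1}=R_i^*Y_iR_i$. Then $Y_0$ is the
charge of this factor after the crossings. Let $Z(u)=\tr_VY_0$. Let $\Lambda_i$ be the
map $X\mapsto(X-\av X)_{W_i}$, extended by the identity on the other factors. By
\eqref{eq:channel}, it has norm $\sqrt N\le2m$, and
\[
 Z(u)=\sum_{i=1}^b\Lambda_i\big(p(u)Y_i\big).
\]
The $i$-th term has zero partial trace on $W_i$ and acts trivially on
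$W_1,\dots,W_{i-1}$. The terms are thus orthogonal, and so are their derivatives
in $u$. We have $\|Y_i\|=1$, $\|\partial_uY_i\|\le4b/m$, $p\le m^{-2}$ and
$|p'|\le m^{-3}$. Therefore
\begin{equation}\label{eq:Z}
 \|\partial_uZ\|\le\sqrt b\cdot2m\cdot\frac{5b}{m^3}=\frac{10\,b^{3/2}}{m^2}.
\end{equation}

Now take a path through $(a,a,0)$, $(a+1,a+1,0)$, $(a+1,a+1,b)$, $(0,0,b)$ and
$(1,1,b)$. Between these points it consists of a \emph{first pair} of letters $1,2$,
a \emph{bundle} of $b$ letters $3$, some further letters $1,2$, and a \emph{last pair}.
The operator $J(a,a,b)$ acts on the first pair and the bundle, while $J(0)$ acts
trivially on the first pair. In $\gamma(a,b)$, we may thus replace $J(a,a,b)$ by its
partial trace $F$ over the first pair.

The operator $J(a,a,b)$ is the difference of the charges of the steps $e_1$ and $e_2$
that end at $(a+1,a+1,b)$. Each of these steps is obtained by moving one letter of the
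first pair to the right across the bundle. Reordering the pair beforehand does not
change the partial trace over it. Hence $F=Z(u_1)-Z(u_2)$.

Next, move the bundle to the right until it runs from $0$ to $(0,0,b)$. These moves
do not involve the last pair, so $F$ still acts trivially on it. We may thus replace
$J(0)$ by its partial trace $F'$ over the last pair. The steps $e_1$ and $e_2$ from the
origin are obtained by moving one letter of that pair to the left across the bundle.
Hence $F'=Z(-u_1)-Z(-u_2)$, with the copies of $W$ listed in reverse order.

Finally, $|\gamma(a,b)|\le\|F\|\,\|F'\|$. Apply \eqref{eq:Z} and $u_1-u_2=\tau$.
\end{proof}

\subsection{Proofs of Theorem~\ref{thm:upper} and of the upper bound in Theorem~\ref{thm:circuit}}

We claim that, whenever $t=\tau T$ exceeds a large constant,
\begin{equation}\label{eq:claim}
 \int|\varphi_T(\eta)|^2\mu_0(d\eta)\le C\tau^2\,t^{-1/7}.
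\end{equation}
The left-hand side equals $\sum_af(a)$, where
\[
 f(a)=\frac1{T^2}\sum_{0\le s,s'<T}\av{j_0^\tau[s]\,j_a^\tau[s']}
 =\int\zeta^a\,|\varphi_T(\eta)|^2|1-\eta|^2d\rho .
\]
For an integer $A\ge1$, let $\Phi_A(\zeta)=\sum_{|a|<A}(1-\frac{|a|}A)\zeta^a$ be the
Fej\'er kernel. It is non-negative and has mean $1$. Set
\[
 I_A=\sum_{|a|<A}\Big(1-\frac{|a|}A\Big)f(a)
 =\int\Phi_A(\zeta)\,|\varphi_T(\eta)|^2|1-\eta|^2d\rho\ \ge0.
\]
Let $B\ge1$ be an integer. From $|\varphi_T|\le1$, $|\varphi_T(\eta)||1-\eta|\le2/T$ and
$|1-\varphi_B(z_3)|\le\frac B2|1-z_3|$, we get
\[
 |\varphi_T(\eta)|^2|1-\eta|^2\le2\,|\varphi_B(z_3)|^2|1-\eta|^2+\frac{2B^2}{T^2}|1-z_3|^2 .
\]
Integrate against $\Phi_A(\zeta)\rho$. The first term contributes at most
$\frac2B\sum_{|a|<A,\,|b|<B}|\gamma(a,b)|$, which Lemmas~\ref{lem:local} and~\ref{lem:far}
control. For the second term, the first density in \eqref{eq:densities} is at most
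$2N/(1-r)\le16m^4$. Altogether, for $m\ge m_0$,
\begin{equation}\label{eq:IA}
 I_A\le C\tau^2\Big(\frac1B+\frac{AB^3}{m^4}+\frac{B^2m^4}{t^2}\Big).
\end{equation}
In $2I_{2A}-I_A$, the coefficient of $f(a)$ is $1$ for $|a|\le A$ and lies in $[0,1]$
otherwise. Take $A=\lceil(2v+1)t\rceil$. By \eqref{eq:LR} and $I_A\ge0$,
\[
 \sum_af(a)\le2I_{2A}+C\tau^2e^{-t}.
\]
Apply \eqref{eq:IA} to $I_{2A}$ with $B=\lceil t^{1/7}\rceil$ and $m=\lceil t^{11/28}\rceil$.
Each of the three terms in the bracket is $O(t^{-1/7})$, which proves \eqref{eq:claim}.

By \eqref{eq:GKcircuit}, this is the upper bound in Theorem~\ref{thm:circuit}. For the
chain, fix a large $t$, take $T=\lfloor t/\tau\rfloor$ and let $\tau\to0$. The functions
$|\varphi_T(e^{i\tau\omega})|^2$ are bounded by $1$ and converge locally uniformly to
$2(1-\cos\omega t)/(\omega t)^2$. By \eqref{eq:GK}, Lemma~\ref{lem:trotter} and \eqref{eq:claim},
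\[
 \frac{D(t)}t\le\int\frac{1-\cos\omega t}{\omega^2t^2}\,(\sigma_0+\sigma_\pi)(d\omega)\le Ct^{-1/7}.
\]
Bounded values of $t$ are covered by $D(t)\le t$. This proves Theorem~\ref{thm:upper}. \qed

\end{document}
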